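\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\ord}{ord}
\newcommand{\Lang}{\mathcal L}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}

\begin{document}

\title{Periodicity of Rauzy schemes without uniform recurrence, and equality of morphic words}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Cut the phase space of a dynamical system into finitely many pieces and record the pieces visited by an orbit. This gives an infinite word, and one would like to recognize self-similarity of the system from the combinatorics of that word. The model case is an irrational rotation coded by a Sturmian word. The evolution of its Rauzy graphs spells out the continued fraction of the angle. By Lagrange's theorem it is eventually periodic exactly for quadratic angles, and these are the angles for which the factors of the word come from a substitution.

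Belov and Mitrofanov extended this picture to graphs with any number of forks. They replaced Rauzy graphs by \emph{Rauzy schemes}, which evolve one edge at a time according to a fixed \emph{method}. The \emph{protocol} records the successive graphs and moves. It depends only on the set of factors of the word, so we say that a word has \emph{morphic language} if it has the same factors as some morphic word.

\begin{theorem}[\cite{BM,KBM}]\label{old}
An aperiodic uniformly recurrent word has morphic language if and only if the protocol of its Rauzy schemes is eventually periodic.
\end{theorem}

The related characterizations by return words, due to Durand \cite{D98,D13b} and to Holton and Zamboni \cite{HZ}, also assume uniform recurrence. For certain purely morphic words that are not uniformly recurrent, stationary Bratteli diagrams \cite{BKM} and descriptions of the bispecial factors \cite{Kl} are known. These use recognizability of the substitution, which a coding can destroy.

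Rauzy schemes exist for every aperiodic recurrent word, and our main theorem covers this whole class. Call an evolution \emph{tight} if for every $k$ there is $T$ such that each of its schemes has an admissible path of at most $T$ edges passing through every edge at least $k$ times. Call a word \emph{power-free} if, for some $K$, it has no nonempty factor $u^K$.

\begin{theorem}\label{main}
Let $W$ be an aperiodic recurrent word, and fix any method of evolution of its Rauzy schemes.

a) The protocol is eventually periodic if and only if $W$ has morphic language and the evolution is tight.

b) If $W$ is power-free, the protocol is eventually periodic if and only if $W$ has morphic language and the number of edges of the schemes does not tend to infinity.
\end{theorem}

An aperiodic uniformly recurrent morphic word is power-free \cite{D13b,DHS}, and its schemes have bounded size \cite[Lemma 3.4]{BM}. So part b) contains Theorem~\ref{old}. The new range includes the fixed point of $a\mapsto aab$, $b\mapsto b$, which has a periodic protocol. On the other hand, uniform recurrence cannot simply be replaced by recurrence in Theorem~\ref{old}: no method gives an eventually periodic protocol for the fixed point of $a\mapsto aba$, $b\mapsto bbb$ (Proposition~\ref{examples}).

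\begin{corollary}\label{linear}
Let $W$ be recurrent, power-free and morphic, with $P(n)$ factors of length $n$. If $\liminf P(n)/n<\infty$, in particular if $W$ is automatic, then some method with finite memory gives an eventually periodic protocol.
\end{corollary}

The periodicity theorem was applied in \cite{BM} to decision problems. Our technique settles a further one, the HD0L $\omega$-equivalence problem. Here no recurrence is assumed.

\begin{theorem}\label{equality}
There is an algorithm that decides whether two arbitrary morphic words $h(\varphi^\infty(a))$ and $h'(\psi^\infty(b))$ are equal.
\end{theorem}

Culik and Harju \cite{CH} solved this problem for purely morphic words in 1984, and Durand \cite{D12} solved it for primitive $\varphi,\psi$. Zantema \cite{Za} gives a sufficient condition for equality. To my knowledge the general case has remained open.

The proof of Theorem~\ref{old} relies on all edges of a scheme having comparable lengths, and this fails without uniform recurrence. The key step here is Lemma~\ref{gap}. We multiply the generating series of two infinite words by a polynomial that opens a wide gap in their exponents. Cutting at the gap turns equality of the words into a finite polynomial identity. Short blocks cause no difficulty, because they go into the coefficient ring.

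Some ingredients are borrowed. Linear algebra over polynomials that encode words was used for finite word equations by Saarela \cite{Sa}. The auxiliary polynomial is in the spirit of Mahler's method \cite{Ni}, and the dimension count resembles Tamari's proof of the Ore condition for group rings. The use of Hilbert's basis theorem follows \cite{AL,Ho}.

\paragraph{Basic definitions.}
We write $u\sqsubseteq w$ if $u$ is a factor of $w$, and $|w|_u$ for the number of its occurrences. The set of factors of $W$ is $\Lang(W)$. An infinite word is \emph{aperiodic} if it is not eventually periodic. It is \emph{recurrent} if every factor occurs infinitely often; then any two factors $u,v$ lie in a factor $uwv$.

If $\varphi(a)=aw$, put $\varphi^\infty(a)=aw\varphi(w)\varphi^2(w)\cdots$. An infinite word $h(\varphi^\infty(a))$, with $h$ a morphism, is \emph{morphic}. One can effectively make $\varphi$ non-erasing and $h$ letter-to-letter, with every letter occurring in $\varphi^\infty(a)$; see \cite[\S3]{D13a}. After replacing $\varphi$ by a computable power, the following also hold \cite[\S4]{DR}:
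\begin{enumerate}
\item the irreducible diagonal blocks of the matrix of $\varphi$ are primitive or zero;
\item for each letter $c$, the words $\varphi(c)$ and $\varphi^2(c)$ contain the same letters;
\item for each letter $c$, we have $|\varphi^n(c)|\sim\kappa n^d\lambda^n$ with an integer $d\ge0$ and real algebraic $\kappa>0$, $\lambda\ge1$.
\end{enumerate}
We call such a presentation \emph{normal} and write $g_n=h\varphi^n$. Normality survives passing to powers. By (2), the relation ``$c'$ occurs in $\varphi(c)$'' is transitive. The constants in (3) can be computed from the Jordan form. If $\lambda=1$, only blocks $(0)$ and $(1)$ are involved, so $|\varphi^n(c)|$ is a rational polynomial in $n$ for large $n$.

\section{Rauzy graphs, Rauzy schemes and markers}

Let $W$ be aperiodic and recurrent. We recall the construction of \cite{BM}, with different bookkeeping for the words on the edges.

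A vertex is \emph{collecting} if it has several incoming edges and one outgoing edge. It is \emph{distributing} if it has one incoming edge and several outgoing edges. A scheme will be a finite strongly connected graph with only these two kinds of vertices. Its \emph{size} is its number of edges. Each edge $x$ has a possibly empty label $\chi(x)$, and each vertex $p$ carries a word $u_p$. A path $s$ from a collecting vertex $p$ to a distributing vertex $q$ is \emph{symmetric}, and its \emph{word} is
\[
F(s)=u_p\,\chi(s)\,u_q .
\]
A symmetric path with one edge is a \emph{supporting edge}, and we call its word a \emph{marker}. A bi-infinite path is \emph{admissible} if all factors of its label lie in $\Lang(W)$. Its subpaths are also called admissible.

The Rauzy graph of order $k\ge0$ has the factors of length $k$ as vertices and those of length $k+1$ as edges. To obtain the initial scheme, label each edge by its last letter. Split each vertex that has several incoming and several outgoing edges into a collecting and a distributing vertex, joined by an edge with empty label. Erase the vertices of in- and out-degree one, concatenating labels. A collecting vertex carries its word of length $k$, and a distributing vertex carries the empty word.

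\begin{definition}
Let $v$ be a supporting edge from $p$ to $q$. Let $x_i$ be the edges entering $p$, and $y_j$ those leaving $q$. The \emph{elementary evolution using $v$} removes $v,p,q$, gives each $x_i$ a new end $p_i$ and each $y_j$ a new origin $q_j$, and joins $p_i$ to $q_j$ by a copy of $v$ whenever $x_ivy_j$ is admissible. We set $u_{p_i}=\chi(v)u_q$ and $u_{q_j}=u_p\chi(v)$, and erase the vertices of in- and out-degree one. An \emph{evolution} is a sequence of \emph{Rauzy schemes} $S_0,S_1,\dots$ obtained in this way from an initial scheme.

A \emph{method} is a rule with finitely many states. From its state and the graph with numbered edges, without the words, it chooses $v$. From these data and the list of admissible paths $x_ivy_j$, it determines its next state and the numbering of the new graph. The \emph{protocol} is the sequence of numbered graphs, chosen edges and lists.
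\end{definition}

The methods of \cite{BM} are those with one state.

Paths of $S_{t+1}$ project to paths of $S_t$ with the same label, and admissible bi-infinite paths lift. So, by induction, every edge is admissible, and every bi-infinite word with factors in $\Lang(W)$ is the label of a path. We also have:
\begin{quote}
$(*)$ For a symmetric path $s$, the passes of any bi-infinite path through $s$ correspond bijectively to the occurrences of $F(s)$ in its label. The factor $\chi(s)$ of $F(s)$ is the label of the pass.
\end{quote}
This is clear for $S_0$. Let $s'$ be a symmetric path of $S_{t+1}$. It neither begins nor ends with a copy of $v$. Take its projection, put $v$ in front if $s'$ begins at some $q_j$, and append $v$ if $s'$ ends at some $p_i$. This gives a symmetric path $s$ of $S_t$ with $F(s)=F(s')$. A bi-infinite path passes through $s'$ exactly where its projection passes through $s$, which proves $(*)$ for $S_{t+1}$.

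By $(*)$ and recurrence, any two finite admissible paths lie, disjointly and in a prescribed order, on an admissible path. Thus each new graph is strongly connected. It is not a cycle, since $W$ is aperiodic.

A \emph{link} is a path that begins with a supporting edge and ends with the next supporting edge it meets. Its inner vertices are first distributing, then collecting. The edge where the type changes determines the link, so a scheme of size $r$ has at most $r$ links. A cycle with vertices of one type would have no entrance or no exit. Hence inner vertices of a link do not repeat, and every bi-infinite path is a sequence of links, consecutive ones sharing a supporting edge. We call a finite or infinite sequence of consecutive links a \emph{walk}.

\begin{lemma}\label{markers}
Let $S$ be a Rauzy scheme of size $r$.

a) Along a bi-infinite path, both the beginnings and the ends of the successive marker occurrences strictly increase. No marker is a factor of another. Links correspond bijectively, through $F$, to the factors of $W$ that contain exactly two marker occurrences, one at each end. A marker-free factor of the label of a bi-infinite path lies in the word of a link.

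b) For a link $e$ leaving the marker $m$, write $F(e)=m\rho(e)$. The words $\rho(e)$ of the links leaving $m$ form a prefix code. The word of a walk $e_1\cdots e_l$ leaving $m$ is $m\rho(e_1\cdots e_l)$.

c) Each marker is a suffix of $\rho(\gamma)$ for some closed walk $\gamma$ of at most $2r$ links.

d) When a marker $m$ is used, the other markers remain, and every new marker properly contains $m$.
\end{lemma}

\begin{proof}
Let a symmetric path $s\ne v$ begin with a supporting edge $v$. By $(*)$, one of $F(s)$, $F(v)$ is a prefix of the other. If $F(s)$ were a prefix of $F(v)$, then by $(*)$ every pass through $v$ would continue along $s$. This is impossible, as $v$ ends at a distributing vertex. So $F(v)$ is a proper prefix of $F(s)$. The mirror statement holds for paths ending with $v$.

Applied to links, this gives the first sentence of a). The rest of a) and b) follows from that sentence and $(*)$.

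For c), complete two different links leaving $m$ to closed walks $\alpha,\beta$ of at most $r$ links each. The words $\rho(\alpha\beta)$ and $\rho(\beta\alpha)$ have equal length and differ by b). Both $m\rho(\alpha\beta)$ and $m\rho(\beta\alpha)$ end with $m$. Hence $|m|<|\rho(\alpha\beta)|$, and we take $\gamma=\alpha\beta$.

For d), let $m=F(v)$. No $x_i$ or $y_j$ is supporting, so the other supporting edges are untouched. A new supporting edge has the word of a symmetric path $s_1vs_2\neq v$ of $S$. Apply the first paragraph to $s_1v$ and $vs_2$.
\end{proof}

\begin{lemma}\label{long}
If the sizes of the schemes $S_t$ do not tend to infinity, then the length of the shortest marker of $S_t$ tends to infinity.
\end{lemma}

\begin{proof}
Let $M$ be the set of markers that appear and are never used. They remain forever, so $M$ is finite. By Lemma~\ref{markers} a), d), no marker is a factor of one used earlier. So used markers never return, and the lengths of the markers outside $M$ tend to infinity with $t$.

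Suppose $M\ne\emptyset$. The used markers give arbitrarily long factors of $W$ containing no word of $M$. By recurrence, infinitely many factors contain exactly two occurrences of words of $M$, one at each end. Each such factor is the word of a link for all large $t$. So the sizes tend to infinity, a contradiction.
\end{proof}

\section{Words and their generating series}

Identify the letters of the output alphabet with distinct integers. For a finite or infinite word $w=w_0w_1\cdots$ put $[w]=\sum w_iz^i$. We write $\ord$ for the order of a Laurent series in $z$, with $\ord0=\infty$.

\begin{definition}
A \emph{frame} consists of an infinite set $I\subset\mathbb N$, positive numbers $L_\nu$ for $\nu\in I$, and finitely many functions $\ell\colon I\to\mathbb Z_{>0}$ whose \emph{weights}
\[
\omega(\ell)=\lim_{\nu\to\infty}\ell(\nu)/L_\nu
\]
exist and are finite. Zero weights are allowed. Let $\Lambda^+$ and $\Lambda$ be the additive monoid and group generated by these functions. The frame is \emph{separated} if each nonzero element of $\Lambda$ has finitely many zeros.
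\end{definition}

Any frame becomes separated on an infinite subset of $I$: choose a subset on which the rank of $\Lambda$ is least.

Let $R=\mathbb Q[\Lambda]$, with basis $z^\ell$. It is a Laurent polynomial ring, hence a domain. Let $\widehat R$ be the ring of formal sums $G=\sum c_\ell z^\ell$ that have exponents in one translate of $\Lambda^+$ and finitely many terms below any given weight. Write $\omega(G)$ for the least weight of a term, with $\omega(0)=\infty$. Then $\omega(GH)=\omega(G)+\omega(H)$.

Since the generators are positive, $z^\ell\mapsto z^{\ell(\nu)}$ defines a ring homomorphism $G\mapsto G(\nu)$ from $\widehat R$ to $\mathbb Q((z))$. Given $\varepsilon>0$, for large $\nu$ the inequality $\ell(\nu)\ge(1-\varepsilon)\omega(\ell)L_\nu$ holds for the generators, and hence on all of $\Lambda^+$. Therefore
\begin{equation}\label{order}
\liminf_{\nu\to\infty}\ \ord G(\nu)/L_\nu\ge\omega(G).
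\end{equation}
In a separated frame, $0\ne Q\in R$ implies $Q(\nu)\ne0$ for large $\nu$.

A sequence $U$ of Laurent polynomials $U(\nu)$ is \emph{moderate with bound $B$} if, for large $\nu$, all exponents of $U(\nu)$ lie in $[-BL_\nu,BL_\nu]$.

\begin{lemma}\label{gap}
Let $G_1,\dots,G_r\in\widehat R$ have exponents in $\Lambda^+$, and let $C>0$.

a) There are $D\ge0$ and $Q,P_1,\dots,P_r\in R$, with $Q\ne0$ and all weights in $[0,D]$, such that $\omega(QG_i-P_i)>D+C$ for all $i$.

b) Let $U_1,\dots,U_r$ be moderate with bound $B<C/2$, and put $E(\nu)=\sum G_i(\nu)U_i(\nu)$. If $\ord E(\nu)/L_\nu\to\infty$, then $\sum P_i(\nu)U_i(\nu)=0$ for large $\nu$.
\end{lemma}

\begin{proof}
a) Let $\Omega=\omega(\Lambda^+)$ and $N(D)=|\Omega\cap[0,D]|$. The monoid $\Omega\subset[0,\infty)$ is finitely generated, so $N$ grows at most polynomially. Hence some multiple $D$ of $C$ satisfies
\[
r\bigl(N(D+C)-N(D)\bigr)<N(D).
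\]
For $\gamma\in\Omega$, the span $R_\gamma$ of the monomials of $R$ of weight $\gamma$ is a free module of rank one over the domain $R_0=\mathbb Q[\ker\omega]$. Send $Q\in\bigoplus_{\gamma\in\Omega,\,\gamma\le D}R_\gamma$ to the parts of $QG_1,\dots,QG_r$ with weights in $(D,D+C]$. This is an $R_0$-linear map from a free module of rank $N(D)$ to one of smaller rank. Take $Q\ne0$ in its kernel, and let $P_i$ be the part of $QG_i$ with weights at most $D$.

b) The Laurent polynomial $\sum P_i(\nu)U_i(\nu)$ has degree at most $(D+B+o(1))L_\nu$. It equals
\[
Q(\nu)E(\nu)-\sum(QG_i-P_i)(\nu)\,U_i(\nu),
\]
so by \eqref{order} its order is at least $(D+C-B-o(1))L_\nu$. As $C>2B$, it vanishes for large $\nu$.
\end{proof}

\begin{proposition}\label{indep}
In a separated frame, let $G_1,\dots,G_r\in\widehat R$ and let $U_1,\dots,U_r$ be moderate. Suppose that $E(\nu)=\sum G_i(\nu)U_i(\nu)$ satisfies $\ord E(\nu)/L_\nu\to\infty$.

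a) Then $E(\nu)=0$ for large $\nu$.

b) If the $G_i$ are linearly independent over $R$, then all $U_i(\nu)=0$ for large $\nu$.
\end{proposition}

\begin{proof}
Moderate sequences, taken up to finitely many terms, form a torsion-free $R$-module. Let $U_1,\dots,U_s$ be a maximal independent subfamily, possibly empty. There are $q\ne0$ and $q_{ij}$ in $R$ with $qU_i=\sum_{j\le s}q_{ij}U_j$ for all $i$. Put $H_j=\sum_iq_{ij}G_i$, so that $qE=\sum_{j\le s}H_jU_j$. Multiplying $q$ and all $q_{ij}$ by a monomial, we may assume that the $H_j$ have exponents in $\Lambda^+$.

Suppose $H_k\ne0$. Apply Lemma~\ref{gap} to $H_1,\dots,H_s$, with $C$ larger than both $\omega(H_k)$ and twice a bound for the $U_j$. We get $\sum P_jU_j=0$, so $P_k=0$ and $\omega(QH_k)>D+C$. But $\omega(QH_k)\le D+\omega(H_k)<D+C$. Thus all $H_j$ vanish, which proves a).

If the $G_i$ are independent, then $H_j\ne0$ for each $j\le s$, because $q_{jj}=q$. So $s=0$, which proves b).
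\end{proof}

Let $\bu$ be an infinite word, and let $f_\nu$ be non-erasing morphisms such that the functions $\ell_c(\nu)=|f_\nu(c)|$ are among the generators of a frame. Put $\ell_w(\nu)=|f_\nu(w)|$. If letters of positive weight occur infinitely often in $\bu$, then
\begin{equation}\label{series}
G_c=\sum_{wc\text{ a prefix of }\bu}z^{\ell_w}\in\widehat R,
\qquad [f_\nu(\bu)]=\sum_cG_c(\nu)\,[f_\nu(c)].
\end{equation}

\begin{corollary}\label{compact}
Let $\bu,\bv$ be infinite words over a finite alphabet, and let $f_\nu$ be non-erasing morphisms for which all $|f_\nu(c)|/L_\nu$ have finite limits. Suppose that letters with positive limit occur infinitely often in each of $\bu,\bv$. If $f_\nu(\bu)$ and $f_\nu(\bv)$ have a common prefix of length $N_\nu$ with $N_\nu/L_\nu\to\infty$, then $f_\nu(\bu)=f_\nu(\bv)$ for infinitely many $\nu$.
\end{corollary}

\begin{proof}
Pass to a separated frame, expand $[f_\nu(\bu)]-[f_\nu(\bv)]$ by \eqref{series}, and apply Proposition~\ref{indep} a).
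\end{proof}

\section{Proof of the main theorem}

Throughout this section $W$ is aperiodic and recurrent.

\begin{lemma}\label{necessary}
If the protocol is eventually periodic, then the evolution is tight and $W$ has morphic language.
\end{lemma}

\begin{proof}
The sizes are bounded, so Lemma~\ref{long} applies. The state of the method is eventually periodic too, and hence so are the projections between consecutive numbered graphs.

A bi-infinite path of $S_t$ is admissible if and only if it lifts to every later scheme. Indeed, if it lifts, then any given factor of its label is eventually marker-free, and so lies in the word of a link. Thus the admissible paths are determined by the later projections, and the pair (graph, set of admissible paths) is eventually periodic in $t$. Each of these finitely many pairs has an admissible path passing $k$ times through every edge. So the evolution is tight.

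Choose $t_0$ and a period $l$ such that all the schemes $S_{t_0+nl}$ have the same graph $S$, of size $r$, and the same admissible paths. We also require that the projection over one period is always the same map $\theta$ from edges to paths. If $\chi$ is the labelling at time $t_0$, the labelling at time $t_0+nl$ is $\chi\theta^n$.

Take an admissible path $\pi=\pi_1\pi_2\pi_3$, where $\pi_2$ contains every link and each of $\pi_1,\pi_3$ passes through every edge at least $2r$ times. For a closed walk $\gamma$, the length $|\rho(\gamma)|$ is the length of the label of the corresponding closed path. So Lemma~\ref{markers} c) shows that, in $S_{t_0+nl}$, the labels of $\pi_1$ and $\pi_3$ are at least as long as any marker. Hence $\chi\theta^n(\pi)$ contains the words of all links of that scheme. It therefore contains any given factor of $W$ when $n$ is large.

Let $s$ be an admissible symmetric path of $S_{t_0}$. Applying this to $F(s)$ extended by one letter on each side, and using $(*)$, we see that $s\sqsubseteq\theta^n(\pi)$ for large $n$. In particular, after replacing $\theta$ by a power, $\theta(\pi)=\alpha\pi\beta$ with $\pi\sqsubseteq\beta$. Put
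\[
\zeta=\pi\beta\,\theta(\beta)\,\theta^2(\beta)\cdots .
\]
Every prefix of $\zeta$ lies in some $\theta^n(\pi)$, and $\zeta$ contains every $\theta^n(\pi)$. So $\Lang(\chi(\zeta))=\Lang(W)$. The word $\chi(\zeta)$ is morphic: add a letter $\star$ with $\theta(\star)=\star\beta$ and $\chi(\star)=\chi(\pi)$.
\end{proof}

For the converse we need to measure the level of a factor by something other than its length. We count the occurrences of a fixed word.

\begin{lemma}\label{presentation}
Let $W$ have morphic language. Then there are a non-erasing $\varphi$, a letter-to-letter $h$, a letter $a$, a word $y$ and constants $C,\vartheta>1$ with the following properties, where $g_n=h\varphi^n$.

a) The word $\varphi(a)$ contains all letters, and contains $a$ at least twice. The factors of the words $g_n(a)$ are exactly those of $W$.

b) For large $n$ we have $|g_n(a)|_y\ge\vartheta^n/C$.

c) Every $f\in\Lang(W)$ with $|f|_y\ge C\vartheta^n$ contains $g_n(a)$.
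\end{lemma}

\begin{proof}
Call a set of words \emph{thin} if some factor of $W$ occurs in none of them. By recurrence, finite unions and finite products of thin sets are thin.

Start from a normal presentation of a word with language $\Lang(W)$. Call a letter $c$ \emph{full} if $\{g_n(c):n\ge0\}$ is not thin. The initial letter is full, and $c$ is full exactly when $\varphi(c)$ contains a full letter. On the full letters, consider the transitive relation ``$c'$ occurs in $\varphi(c)$''. Choose $a$ in a terminal strongly connected component, and keep only the letters of $\varphi(a)$. Now the image of every full letter contains all letters. By the Perron--Frobenius theorem, for full $c$ the number of full letters in $\varphi^n(c)$ has order $\vartheta^n$, for some $\vartheta\ge1$.

Let $Z$ be the set of factors of the words $\varphi^N(a)$ that have no full letter. We claim that $h(Z)$ is thin.

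For full $c$, let $s_n(c)$ be the part of $\varphi^n(c)$ after its last full letter, and $p_n(c)$ the part before its first full letter. Consider the last common ancestor of two successive full letters of $\varphi^N(a)$. It shows that each word of $Z$ lies in some word
\[
s_n(c)\,\varphi^n(w)\,p_n(c'),
\]
where $w$ has bounded length and no full letter. The words $g_n(w)$ form a thin set. By symmetry it remains to treat the words $h(s_n(c))$.

Let $c^*$ be the last full letter of $\varphi(c)$. Passing to a power, assume that $c^{**}=c^*$. Then
\[
s_{n+1}(c)=s_n(c^*)\,\varphi^n(s_1(c)),\qquad
s_n(c^*)=u\varphi(u)\cdots\varphi^{n-1}(u),
\]
where $u=s_1(c^*)$. So it suffices to show that the prefixes of $V=h(u\varphi(u)\cdots)$ form a thin set. Otherwise $\Lang(V)=\Lang(W)$, so $V$ is aperiodic and recurrent. Aperiodicity forces $|\varphi^n(u)|\to\infty$. By recurrence, every factor of $W$ then lies in some $g_n(u\varphi(u))$. But these words form a thin set. This proves the claim.

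Choose $y\in\Lang(W)$ occurring in no word of $h(Z)$. Each occurrence of $y$ in $g_N(a)$ covers a full letter of $\varphi^N(a)$, and each position is covered by at most $|y|$ occurrences. So an occurrence of a word $f$ covers at least $|f|_y/|y|$ full letters. Since $|f|_y$ is unbounded, $\vartheta>1$.

For c), place $f$ in $g_N(a)$ with $N>n$, and cut $g_N(a)$ into blocks $g_{n+1}(c)$. If $C$ is large, $f$ meets three blocks with $c$ full. It contains the middle one, and hence contains $g_n(a)$. For b), choose $n_0$ with $y\sqsubseteq g_{n_0}(c)$ for all full $c$, and count the full letters of $\varphi^{n-n_0}(a)$. Finally, $\vartheta>1$ implies that $\varphi(a)$ has at least two occurrences of full letters. Replacing $\varphi,\vartheta$ by their squares gives a).
\end{proof}

Fix these data and any evolution of the schemes of $W$. In the next two statements we assume:
\begin{quote}
(H) The schemes $S_t$ have size at most $r$ for all $t$ in an infinite set $I$, and either $W$ is power-free or the evolution is tight.
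\end{quote}
Let $n(t)$ be the least $n$ such that $g_n(a)$ contains a marker of $S_t$. By Lemma~\ref{long}, $n(t)\to\infty$.

\begin{lemma}\label{count}
For each $j$, the number of occurrences of markers of $S_t$ in $g_{n(t)+j}(a)$ is bounded for $t\in I$.
\end{lemma}

\begin{proof}
Let $t\in I$ be large and put $n=n(t)$.

Suppose that $W$ has no $K$th power. The word $g_{n+j}(a)$ is a product of $|\varphi^{j+2}(a)|$ blocks $g_{n-2}(c)$. They are factors of $g_{n-1}(a)$, hence marker-free. So each marker occurrence crosses a junction of blocks. Two occurrences of a marker $m$ are more than $|m|/K$ apart, so at most $K$ of them cross a given junction. There are at most $r$ markers, and the bound follows.

Suppose that the evolution is tight. For a link $e$ leaving $m$, put $\mu(e)=|F(e)|_y-|m|_y$, and let $\mu_t$ be the largest $\mu(e)$. Markers are longer than $y$, so the word of a walk $e_1\cdots e_l$ leaving $m$ has $|m|_y+\sum\mu(e_i)$ occurrences of $y$. By Lemma~\ref{markers} c), $|m|_y\le2r\mu_t$, and hence $|F(e)|_y\le(2r+1)\mu_t$.

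The marker-free word $g_{n-1}(a)$ lies in some $F(e)$. By Lemma~\ref{presentation} b), $\mu_t\ge\varepsilon\vartheta^n$ with $\varepsilon>0$ independent of $t$. Fix $k\ge C\vartheta^j/\varepsilon$. Extend the path given by tightness to whole links. This gives an admissible walk of bounded length that uses every link at least $k$ times. Its word has at least $k\mu_t\ge C\vartheta^{n+j}$ occurrences of $y$, so it contains $g_{n+j}(a)$. It has boundedly many marker occurrences.
\end{proof}

\begin{proposition}\label{repeat}
Infinitely many schemes $S_t$ have the same numbered graph and the same admissible paths.
\end{proposition}

\begin{proof}
Write $\varphi(a)=\alpha a\beta$ with $a\sqsubseteq\beta$, and put $\bu=a\beta\varphi(\beta)\varphi^2(\beta)\cdots$. Each prefix of $\bu$ lies in some $\varphi^j(a)$, and $\bu$ contains every $\varphi^j(a)$. So $V_t=g_{n(t)}(\bu)$ has language $\Lang(W)$. By Lemma~\ref{markers},
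\[
V_t=w_t\,\rho_t(\xi_t),
\]
where $w_t$ is the shortest prefix ending with a marker of $S_t$, and $\xi_t$ is an infinite walk. The factors of $\xi_t$ are exactly the finite admissible walks. It is therefore enough to show that infinitely many $\xi_t$ coincide.

Shrink $I$ so that the numbered graph is constant and $\xi_t$ converges, link by link, to a walk $\xi$. Consider the alphabet formed by the letters of $\bu$, the links occurring in $\xi$, and a new letter $\star$. Define
\[
f_t(c)=g_{n(t)}(c),\quad f_t(e)=\rho_t(e),\quad f_t(\star)=w_t,\qquad L_t=|g_{n(t)}(a)|.
\]
We check the hypotheses of Corollary~\ref{compact} for $\bu$ and $\star\xi$.

First, $|f_t(c)|\le|g_{n(t)+1}(a)|=O(L_t)$. Let $w$ be a prefix of $\bu$ with $i+1$ occurrences of $a$. Then $f_t(w)$ has at least $i+1$ marker occurrences. For large $t$ it therefore begins with $f_t(\star\xi[1]\cdots\xi[i])$. So all letters have images of length $O(L_t)$, and we may shrink $I$ until the ratios converge. The letter $a$ has weight one and occurs infinitely often in $\bu$.

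Next, by Lemma~\ref{count}, $f_t(w)$ has at most $T$ marker occurrences, with $T$ independent of $t$. So for large $t$ it is a prefix of $f_t(\star\xi[1]\cdots\xi[T])$. Its length is at least $(i+1)L_t$, and $i$ is arbitrary. Hence $\star\xi$ has infinite total weight, and the common prefix of $f_t(\bu)$ and $f_t(\star\xi)$ is eventually longer than any fixed multiple of $L_t$.

Corollary~\ref{compact} now gives $\rho_t(\xi_t)=\rho_t(\xi)$ for infinitely many $t$. For large $t$ both walks leave the same marker, so $\xi_t=\xi$ by Lemma~\ref{markers} b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
A tight evolution has schemes of bounded size. So Lemma~\ref{necessary} gives necessity in both parts, and the conditions of either part imply (H). By Proposition~\ref{repeat}, there are then two times with the same numbered graph, admissible paths and state of the method. These three data determine the current entry of the protocol and the three data at the next time. Hence the protocol is eventually periodic.
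\end{proof}

\begin{proof}[Proof of Corollary~\ref{linear}]
The Rauzy graph of order $n+1$ is the line graph of that of order $n$, with the inadmissible transitions at bispecial vertices removed. So the evolution that always uses a shortest marker passes through the graphs of the initial schemes of all higher orders. The graph of order $n$ has all degrees at least three, and hence at most $3(P(n+1)-P(n))$ edges. This is bounded for infinitely many $n$, so (H) holds.

Take two times $t<t'$ from Proposition~\ref{repeat}. A method with finite memory can perform the first $t'$ steps and then repeat the steps from $t$ to $t'$ forever. For automatic words $P(n)=O(n)$; see \cite{AS}.
\end{proof}

\begin{proposition}\label{examples}
a) The word $\varphi^\infty(a)$ with $\varphi(a)=aab$, $\varphi(b)=b$ has a periodic protocol.

b) The word $\varphi^\infty(a)$ with $\varphi(a)=aba$, $\varphi(b)=bbb$ has no eventually periodic protocol.
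\end{proposition}

\begin{proof}
Both words are aperiodic and recurrent. Both contain every $b^j$, so neither is uniformly recurrent.

a) The scheme of order $0$ has the empty marker and two links, with $\rho$-words $a$ and $b$. Use the empty marker, and then the marker $a$. Since $aaa$ and $bab$ are not factors, we obtain the single marker $b$ and two links, with $\rho$-words $aab$ and $b$. As the word is fixed by $\varphi$, the admissible walks are the same as at the start. The two steps can thus be repeated forever.

b) Suppose that the evolution is tight. The constant word $\cdots bbb\cdots$ labels a path, so $S_t$ has exactly one marker of the form $b^{j(t)}$. By Lemma~\ref{long}, $j(t)\to\infty$. When this marker is used, a new supporting edge contains each copy of the old one at most once. As the sizes are bounded, $j(t+1)-j(t)$ is bounded. So for each large $n$ there is $t$ with $j=j(t)=2\cdot3^n+O(1)$.

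The word of an admissible walk using every link twice contains $b^ja$ twice. It therefore contains a maximal run of $b$'s of length at least $j$. Lengths of maximal runs are powers of $3$, so the walk has at least $3^{n+1}-j$ links. This contradicts tightness. Now apply Lemma~\ref{necessary}.
\end{proof}

\section{Equality of morphic words}

Let $W=h(\varphi^\infty(a))$ and $W'=h'(\psi^\infty(b))$ be arbitrary morphic words with normal presentations. Put $g'_m=h'\psi^m$ and
\[
p(n)=|\varphi^n(a)|\sim\kappa n^d\lambda^n,\qquad
q(m)=|\psi^m(b)|\sim\kappa'm^e\mu^m .
\]
Write $\varphi^\infty(a)=a\bu$, $\psi^\infty(b)=b\bv$ and $\Delta p(n)=p(n+1)-p(n)$.

If $\varphi(a)=aw$, then $\bu=w\varphi(w)\cdots$ and
\[
|g_n(\varphi^j(w))|=\Delta p(n+j)\sim\lambda^j\Delta p(n).
\]
So for each letter $c$ of $\bu$, the ratio $|g_n(c)|/\Delta p(n)$ has a finite limit. The limit is positive for some letter of each $\varphi^j(w)$. Let $\Gamma\subset\mathbb R$ be the group generated by these limits. If $\lambda=1$, then $\Gamma\subset\mathbb Q$. Define $\Gamma'$ in the same way for $\bv$ and $\Delta q$.

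\begin{definition}
An \emph{alignment of ratio $\tau>0$} is a sequence of pairs $(n,m)$, both tending to infinity, along which $\Delta q(m)/\Delta p(n)\to\tau$, the number $\delta=q(m)-p(n)$ is positive, and $\delta/\Delta p(n)$ has a finite limit.
\end{definition}

An alignment gives a frame with $L=\Delta p(n)$. Its generators are $\delta$, $|g_n(c)|$ and $|g'_m(c')|$, for the letters $c$ of $\bu$ and $c'$ of $\bv$. We have $W=g_n(a)g_n(\bu)$ and $W'=g'_m(b)g'_m(\bv)$. So \eqref{series} gives, at each pair of the alignment,
\begin{equation}\label{difference}
z^{-p(n)}\bigl([W]-[W']\bigr)=U_0+\sum_cG_cU_c-\sum_{c'}z^\delta G'_{c'}U'_{c'} .
\end{equation}
Here $U_c=[g_n(c)]$ and $U'_{c'}=[g'_m(c')]$ are moderate, and
\[
U_0=z^{-p(n)}\bigl([g_n(a)]-[g'_m(b)]\bigr).
\]
If $W=W'$, then $U_0$ has exponents in $[0,\delta)$ and is moderate too.

\begin{lemma}\label{rational}
If $W=W'$ and there is an alignment of ratio $\tau$ with $\Gamma\cap\tau\Gamma'=\{0\}$, then $W$ is eventually periodic.
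\end{lemma}

\begin{proof}
Pass to a separated frame. Among the $G_c$ choose a maximal family $G_1,\dots,G_r$ such that $1,G_1,\dots,G_r$ are independent over $R$. Choose $G'_1,\dots,G'_s$ likewise.

We claim that $1$, the $G_i$ and the $G'_j$ are jointly independent. Consider a relation $q_0+\sum q_iG_i=\sum q'_jG'_j$ over $R$. The weights on the left lie in finitely many cosets of $\Gamma$, and those on the right in finitely many cosets of $\tau\Gamma'$. A coset of $\Gamma$ and a coset of $\tau\Gamma'$ share at most one point. So both sides have finitely many terms and belong to $R$. By the choice of the two families, all coefficients vanish.

By maximality there is $0\ne Q\in R$ with
\[
Q\sum_cG_cU_c=V_0+\sum_iG_iV_i,\qquad
Q\sum_{c'}z^\delta G'_{c'}U'_{c'}=V'_0+\sum_jG'_jV'_j,
\]
where all $V_i,V'_j$ are moderate. Multiply \eqref{difference} by $Q$ and apply Proposition~\ref{indep} b). Far along the alignment we get $V_1=\dots=V_r=0$, so $Q\cdot[g_n(\bu)]=V_0$ with $Q\ne0$. Thus $[W]$ is a rational function. Its coefficients satisfy a linear recurrence and take finitely many values, so they are eventually periodic.
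\end{proof}

The next statement is a form of Cobham's theorem. Durand \cite{D11} proved it for multiplicatively independent $\lambda,\mu>1$, and Durand and Rigo \cite{DR} for $\lambda=1<\mu$. We also need the conclusions about degrees and leading coefficients, so we prove all cases.

\begin{proposition}\label{cobham}
If $W=W'$ is aperiodic, then there are integers $i,j\ge1$ such that
\begin{equation}\label{commensurable}
d=e,\qquad\lambda^i=\mu^j,\qquad\text{and}\quad\kappa i^d=\kappa'j^d\ \text{ if }\lambda=1 .
\end{equation}
\end{proposition}

\begin{proof}
Suppose not. Up to symmetry there are three cases.

\emph{Case 1: $\lambda,\mu>1$.} Either $\lambda,\mu$ are multiplicatively independent, or they are dependent and $d\ne e$. In both situations the numbers $m^e\mu^m/(n^d\lambda^n)$ are dense in $(0,\infty)$ \cite[\S5.1]{DR}. So for every $x>1$ there is a sequence of pairs tending to infinity with $q(m)/p(n)\to x$. It is an alignment of ratio $x(\mu-1)/(\lambda-1)$. Only countably many $\tau$ have $\Gamma\cap\tau\Gamma'\ne\{0\}$, so Lemma~\ref{rational} gives a contradiction.

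\emph{Case 2: $\lambda=\mu=1$ and $d=e$.} Then $x=(\kappa/\kappa')^{1/d}$ is irrational. For each $n$ take the least $m$ with $q(m)>p(n)$. Then $m\sim xn$ and $\delta=O(n^{d-1})$. So a subsequence is an alignment of ratio $x^{d-1}=\kappa/(\kappa'x)$, which is irrational. Since $\Gamma,\Gamma'\subset\mathbb Q$, Lemma~\ref{rational} again gives a contradiction.

\emph{Case 3: $\lambda=1$, and either $\mu>1$ or $e>d$.} Call a letter $c$ growing if $|\varphi^n(c)|\to\infty$. Choose $c$ in a terminal strongly connected component of the growing letters. Polynomial growth forces $\varphi(c)=wcw'$, where $ww'$ is nonempty and has no growing letter. The sequences $\varphi^n(w)$ and $\varphi^n(w')$ are eventually periodic. So $W$ has arbitrarily long factors with some fixed period $l$.

Let $Y[k]=0$ if $W[k]=W[k+l]$, and $Y[k]=1$ otherwise. The word $Y$ has infinitely many $1$'s and arbitrarily long runs of $0$'s. So it has infinitely many different factors $10^k1$, which we call \emph{gaps}. Let $\sigma(N)$ be the number of different gaps in its prefix of length $N$.

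The word $Y$ has presentations with the same functions $p$ and $q$. Indeed, take as letters the factors $w$ of length $l+1$ of $\varphi^\infty(a)$, and send $w$ to the sequence of the first $|\varphi(w[1])|$ such factors of $\varphi(w)$; do the same for $\psi$. Pass to powers that make these presentations normal, and keep the notation $\varphi,\psi,g,g'$ for them.

Each gap in $g'_m(b)$ lies in some $g'_{k+1}(c')$, $k<m$, and crosses one of the junctions between its blocks of level $k$. At most one gap crosses a given junction. Hence $\sigma(q(m))=O(m)$, which gives $\sigma(N)=o(N^{1/d})$.

Now use $\varphi$. Whether $g_k(c)$ contains $1$ does not depend on $k\ge1$; call $c$ marked if it does. For marked $c$, let $\eta_c(k)$ be the number of leading zeros of $g_k(c)$. If $wc_1$ is the prefix of $\varphi(c)$ ending at its first marked letter, then
\[
\eta_c(k+1)=|\varphi^k(w)|+\eta_{c_1}(k)\qquad(k\ge1).
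\]
So $\eta_c(k)$ is eventually a polynomial in $k$ on each residue class modulo some integer. The same holds for trailing zeros. It therefore holds for the length of the gap of $g_{k+1}(c)$ that crosses a given junction, when that gap exists.

Gaps have unbounded length, so one of these finitely many polynomials is not constant. Since $g_{k+1}(c)\sqsubseteq g_{k+2}(a)$, we get $\sigma(p(n))\ge\varepsilon n$ for some $\varepsilon>0$ and all large $n$. This contradicts $\sigma(N)=o(N^{1/d})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{equality}]
If $W\ne W'$, comparing letters eventually detects it. It suffices to give a procedure that halts exactly when $W=W'$, and to run the two in parallel. The procedure has two parallel branches.

The first branch searches for finite words $u,v$ with $W=W'=uv^\infty$. For given $u,v$ this is decidable. We must check that all $g_n(a)$ lie in the regular language of prefixes of $uv^\infty$, and likewise for $g'_n(b)$. The image of the tuple $(g_n(c))_c$ in the finite syntactic monoid determines the image of the next tuple, so this is a finite check. This branch halts exactly when the words are equal and eventually periodic.

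The second branch searches for $i,j$ satisfying \eqref{commensurable}. By Proposition~\ref{cobham}, it finds them if the words are equal and aperiodic. Suppose they are found. Replace $\varphi,\psi$ by $\varphi^i,\psi^j$. Then pass to a common power so that no quotient of two distinct nonzero eigenvalues of the two matrices is a root of unity. By \eqref{commensurable}, we can compute $k$ such that
\[
\bigl(q(n+k)-p(n)\bigr)/\Delta p(n)
\]
has a finite positive limit. The pairs $(n,n+k)$, for large $n$, form an alignment.

The elements of $\Lambda$ are now non-degenerate linear recurrence sequences. By the Skolem--Mahler--Lech theorem \cite{EPSW}, a nonzero such sequence has finitely many zeros. So the frame is separated. We never need to locate these zeros. Equality in $\Lambda$ is eventual equality of linear recurrence sequences, which is decidable, and weights are computable real algebraic numbers.

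Choose an integer $B$ larger than the weights of all generators, and put $C=3B$. Apply Lemma~\ref{gap} a) to the series $1$, $G_c$ and $z^\delta G'_{c'}$. It gives $D$, $Q$ and truncations $Q$, $P_c$ and $P'_{c'}$ respectively. These can be found by exhaustive search, since checking a candidate involves only a computable finite part of each series. Put
\[
T(n)=Q(n)U_0(n)+\sum_cP_c(n)U_c(n)-\sum_{c'}P'_{c'}(n)U'_{c'}(n).
\]
We claim that
\begin{equation}\label{test}
W=W'\quad\Longleftrightarrow\quad T(n)=0\text{ for all large }n .
\end{equation}
The forward implication is Lemma~\ref{gap} b), applied to \eqref{difference}. Conversely, if $T(n)=0$, then \eqref{difference} gives
\begin{align*}
Q(n)\,z^{-p(n)}\bigl([W]-[W']\bigr)
={}&\sum_c(QG_c-P_c)(n)\,U_c(n)\\
&-\sum_{c'}(Qz^\delta G'_{c'}-P'_{c'})(n)\,U'_{c'}(n).
\end{align*}
By \eqref{order}, the right side has order at least $(D+C-o(1))L_n$. For large $n$, the Laurent polynomial $Q(n)$ is nonzero and has order at most $(D+o(1))L_n$. So $W$ and $W'$ agree on their first $p(n)$ letters for all large $n$. This proves \eqref{test}.

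It remains to detect eventual vanishing of $T$. Let $X_n$ be the tuple of all
\[
z^{\pm|g_n(c)|},\quad[g_n(c)],\quad z^{\pm|g'_{n+k}(c')|},\quad[g'_{n+k}(c')],
\]
where $c,c'$ now range over the two whole alphabets. Since $[uv]=[u]+z^{|u|}[v]$, we have $X_{n+1}=\Phi(X_n)$ for an explicit polynomial map $\Phi$ over $\mathbb Q$. Also $T(n)=H(X_n)$ for an explicit polynomial $H$ over $\mathbb Q$. By Hilbert's basis theorem there is $s$ with
\[
H\circ\Phi^{s+1}\in(H,\ H\circ\Phi,\ \dots,\ H\circ\Phi^s),
\]
and it can be computed by testing ideal membership. If $T$ vanishes at $s+1$ consecutive indices, it therefore vanishes at all later ones. The second branch searches for such a run of zeros. By \eqref{test}, it finds one exactly when $W=W'$.
\end{proof}

\end{document}
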